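# Slopes of abelian varieties over number fields via theta functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the maximal Arakelov slope of the tangent space of a polarized abelian variety over a number field is at most half the logarithm of its Faltings height, up to a constant depending only on the dimension. The logarithm is necessary in every dimension $g\ge2$, and $\frac12$ is the best factor valid in all dimensions. In particular, the semipositivity of the Hodge bundle fails over number fields by an unbounded amount. For eigenlines of real multiplication we determine the exact growth up to a bounded error.

The proofs rest on jets of theta functions along a line, and on the vanishing of integral Hilbert modular forms of non-parallel weight along Goren–Oort divisors.

**Contents.** 1. Introduction · 2. Hermitian bundles attached to abelian varieties · 3. Jets of theta functions along a line · 4. Hilbert modular varieties · 5. Vanishing along Goren–Oort divisors · 6. Eigenlines of large degree · 7. Notations

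## 1. Introduction

Our goal is to decide whether the Hodge bundle of an abelian variety over a number field is semipositive, and to measure the defect. Both the upper and the lower bound come from automorphic objects whose weight is concentrated in one direction of the tangent space.

**Semipositivity of the Hodge bundle.** For a semistable family of abelian varieties over a complex projective curve, every quotient of the Hodge bundle has non-negative degree ([Gri70], [Ka81]). Dually, the relative Lie algebra has maximal slope at most zero. In characteristic $p$ this fails for the pencils of Moret-Bailly [MB81].

Over a number field, the Néron model and the Riemann form turn the tangent space $t_A$ of a polarized abelian variety $(A,L)$ of dimension $g$ into a hermitian vector bundle. The analogue of semipositivity would be a bound for its maximal slope $\hat\mu_{\max}(t_A)$ in terms of $g$ alone.

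**Bounding the slopes.** The maximal slopes of $t_A$ and $t_A^\vee$ measure the arithmetic cost of differentiation, and so they enter the slope method in transcendence theory. They were estimated by Bost [Bo96a], Graftieaux [Gra01] and Gaudron [Ga19]. All these estimates are linear in the Faltings height. Gaudron's bound for $t_A^\vee$ has leading coefficient $0.6g+1$, and it is still the one used in [GG26]. For principal polarizations, the geometric theorem and the height machine give $\hat\mu_{\max}(t_A)\le\varepsilon h(A)+c(g,\varepsilon)$. To our knowledge it was open whether $\hat\mu_{\max}(t_A)$ is bounded, and if not, how it grows.

We write $h(A)\geq0$ for the stable Faltings height, normalized as in Section 2.

**Theorem 1.1.** *Every polarized abelian variety $(A,L)$ of dimension $g$ over a number field satisfies*
$$\hat\mu_{\max}(t_A)\ \le\ \tfrac12\log\bigl(1+h(A)\bigr)+12g\log(8g).$$

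The bound does not depend on the field or on the degree of $L$. For the cotangent space it gives the leading coefficient one. Products with an elliptic curve of large height show that this coefficient is optimal.

**Corollary 1.2.** *In the same situation,*
$$\hat\mu_{\max}(t_A^\vee)\ \le\ h(A)+\tfrac12\log h^0(A,L)+\tfrac{g-1}2\log\bigl(1+h(A)\bigr)+12g^2\log(8g).$$

**Real multiplication.** Let $F$ be a totally real field of degree $g\ge2$. Consider principally polarized abelian varieties of dimension $g$ over $\overline{\mathbb Q}$ with a self-adjoint action of $\mathcal O_F$. Their tangent spaces split into eigenlines $W_\sigma$, indexed by the embeddings $\sigma$ of $F$.

**Theorem 1.3.** *There is a constant $c(F)$ such that the following holds for every $\sigma$.*

*a) Every such abelian variety satisfies*
$$\widehat{\deg}\,W_\sigma\ \le\ \frac{g-1}{2g}\log\bigl(1+h(A)\bigr)+c(F).$$

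*b) For every $h_0$, the abelian varieties with $h(A)\ge h_0$ and*
$$\widehat{\deg}\,W_\sigma\ \ge\ \frac{g-1}{2g}\log\bigl(1+h(A)\bigr)-c(F)$$
*are Zariski dense in the Hilbert modular variety.*

Since totally real fields of every degree exist, the two theorems answer the question above.

**Corollary 1.4.** *For every $g\ge2$ the slope $\hat\mu_{\max}(t_A)$ is unbounded on abelian varieties of dimension $g$, and*
$$\frac12-\frac1{2g}\ \le\ \limsup_{h(A)\to\infty}\frac{\hat\mu_{\max}(t_A)}{\log h(A)}\ \le\ \frac12 .$$
*In particular, the factor $\frac12$ in Theorem 1.1 cannot be replaced by a smaller number independent of $g$.*

**Remark 1.5.** We do not determine this upper limit for a fixed $g$. The abelian varieties in Theorem 1.3 b) come from an existence theorem and are not explicit.

**Strategy of the proof.** For the upper bounds we apply Bost's slope method to a line $W\subset t_A$. We restrict theta functions, multiplied by polynomials on $W$, to the one-parameter subgroup tangent to $W$. A derivative of order $k$ is integral at the finite places and has size about $k^{k/2}$ at infinity. Taking $k$ comparable to $h(A)$ gives Theorem 1.1. For an eigenline, a proportion $1/g$ of the primes preserves $W$ under the $p$-th power map. These primes divide the derivatives and improve the constant.

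**Forms of non-parallel weight.** The other primes produce the lower bound. Modulo such a prime, the nef line bundle $\omega_\sigma$ dual to $W_\sigma$ is no longer nef (compare [La15]). Diamond and Kassaei [DK17] used the resulting negative curves to show that mod $p$ forms of very non-parallel weight are divisible by partial Hasse invariants. We prove a version in mixed characteristic with about twice their exponent (Proposition 5.1).

We then evaluate the forms at suitable points of the diagonal modular curve and find that integral forms of such weights have large norm. By a theorem of Qu and Yin [QY24], the absence of small sections forces points of small height.

## 2. Hermitian bundles attached to abelian varieties

In this section we fix normalizations and state the results from Arakelov geometry that enter the upper bounds.

### 2.1. Degrees and slopes

For a place $v$ of a number field $K$ we put $n_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$, and we normalize $|p|_v=1/p$ for $v\mid p$. All degrees and heights are divided by $[K:\mathbb Q]$, so we may enlarge $K$ freely. A subspace of a hermitian bundle carries the saturated lattice and the induced metrics. The slope $\hat\mu$ is the degree divided by the rank, and $\hat\mu_{\max}$ is the largest slope of a non-zero subspace.

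Suppose that $\mathcal E=\mathcal E_0\supset\mathcal E_1\supset\dots\supset0$ is a filtration, where $\mathcal E_{k+1}$ is the kernel of a $K$-linear map $\varphi_k$ from $\mathcal E_k$ to a hermitian line bundle $\mathcal G_k$. The *slope inequality* [Bo96a] reads
$$\widehat{\deg}\,\mathcal E\ \le\ \sum_{k:\ \varphi_k\ne0}\Bigl(\widehat{\deg}\,\mathcal G_k+\sum_vn_v\log\|\varphi_k\|_v\Bigr).\tag{2.1}$$
Zhang's absolute Siegel lemma ([Zh95a], see [BC13, Section 3]) states that
$$\hat\mu_{\max}(\mathcal E)\ \le\ \sup_W\widehat{\deg}\,W+\tfrac12\log\operatorname{rk}\mathcal E,\tag{2.2}$$
where $W$ runs over the lines in $\mathcal E\otimes\overline{\mathbb Q}$.

### 2.2. The tangent space and theta functions

We always take $K$ so large that $A$ is semistable. Then $t_A$ is the Lie algebra of the Néron model, with $\|u\|_v^2=H_v(u,u)$ for the hermitian Riemann form $H_v$ of $L$.

Let $h_{\rm Fal}$ be the Faltings height for the norm $\|\alpha\|^2=(2\pi)^{-g}\left|\int\alpha\wedge\bar\alpha\right|$. We put $h(A)=h_{\rm Fal}(A)+\frac g2\log2\pi$, which is non-negative by a theorem of Bost. Comparing the two metrics on $\det t_A$ gives
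$$\widehat{\deg}\,t_A=-h(A)-\tfrac12\log h^0(A,L)+\tfrac g2\log(2\pi^2).\tag{2.3}$$

**Theorem 2.1** (Moret-Bailly, Bost; [Bo96b, Theorem 4.10], see also [Pa12, Section 3]). *Let $L$ be symmetric and ample with $n=h^0(A,L)$, and fix finitely many torsion points of $A$. After enlarging $K$, there are a semistable model $\mathcal A$ over $\mathcal O_K$ and a hermitian extension $\mathcal L$ of $L$ with translation-invariant curvature, such that the following holds.*

*a) Each of the given points extends to a section $x$ of $\mathcal A$, and $\widehat{\deg}\,x^*\mathcal L=0$.*

*b) The bundle $\mathcal V=H^0(\mathcal A,\mathcal L)$, with the $L^2$-norms for the Haar probability measures, has slope $-\frac12h(A)+\frac14\log n$.*

### 2.3. The $p$-curvature of a line

Let $W\subset t_A$ be a line, let $v\mid p$, and let $\partial$ generate $W$ over the valuation ring $\mathcal O_v$. Modulo $p$, the $p$-th power of the invariant derivation $\partial$ is again an invariant derivation $\partial^{[p]}$.

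Let $\mathfrak a_v\subset\mathcal O_v$ be the smallest ideal containing $p$ modulo which $\partial^{[p]}$ is a multiple of $\partial$. Define $c_v\in[0,1]$ by $|\mathfrak a_v|_v=p^{-c_v}$, and put
$$\Sigma_P(W)=\sum_{p\le P}\ \sum_{v\mid p}n_v\,c_v\,\frac{\log p}p .$$
This number does not change when $K$ is enlarged. The use of $p$-curvature in slope estimates follows [Bo01].

## 3. Jets of theta functions along a line

In this section $A$ is principally polarized by a symmetric line bundle $\Theta$, and $h=h(A)$. Let $W\subset t_A$ be a line, and let $B$ be the smallest abelian subvariety whose tangent space contains $W$. We prove the following two estimates and deduce Theorem 1.1 at the end.

**Proposition 3.1.** *We have*
$$\widehat{\deg}\,W\le\tfrac12\log(1+h)+\tfrac12\log\bigl(4300\cdot8^g\,(g+1)\,(g+2)!\bigr).$$

**Proposition 3.2.** *If $B=A$, then for every $P\ge2$*
$$\widehat{\deg}\,W+\Sigma_P(W)\ \le\ \frac{g+1}{2g}\log P+\frac hP+O_g(1).$$

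We fix integers $N\ge2$ and $M\ge1$, and we set
$$L=\Theta^{\otimes N},\qquad n=N^g,\qquad k_0=2^g(g+1)(g+1)!\,Mn,\qquad R=(18Nk_0)^{1/2}.$$
The bundle $L$ is globally generated. The metric on $t_A$ remains the one defined by $\Theta$.

### 3.1. A zero estimate

The next lemma is a special case of Philippon's method [Ph86]. We include the argument, since we need uniformity in $A$ and $W$.

**Lemma 3.3.** *Let $x\in A(\mathbb C)$, let $0\neq w\in W$, and let $s$ be a section of $\mathcal O(M)\boxtimes L$ on $\mathbb P^1\times A$. If $s$ does not vanish identically on the curve $z\mapsto(z,x+\exp(zw))$, then its order at $z=0$ is at most $k_0$.*

*Proof.* The curve is a trajectory of the global vector field $\partial=d/dz+\partial_w$. Let $J_r$ be the ideal sheaf generated locally by $s,\partial s,\dots,\partial^rs$. Put $\mathcal N=\mathcal O(M)\boxtimes L^{\otimes2}$, an ample and globally generated bundle of degree $d=2^g(g+1)!\,Mn$.

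We first check that $J_r\otimes\mathcal N$ is globally generated. Let $s'$ be a section of $L$ and let $u^{r+1}=0$. By the theorem of the square, the product
$$s\bigl(z+u,\,y+\exp(uw)\bigr)\cdot s'\bigl(y-\exp(uw)\bigr)$$
is a polynomial in $u$ whose coefficients are sections of $\mathcal N$. They generate $J_r$ wherever $s'\ne0$.

Suppose that the order exceeds $k_0=(g+1)d$. Then the decreasing sets $Z(J_{id})$, for $0\le i\le g+1$, all contain $(0,x)$. Their dimensions at this point lie between $0$ and $g$. Hence two consecutive ones, $Z(J_{id})$ and $Z(J_{(i+1)d})$, share an irreducible component $V$ through $(0,x)$.

The variety $V$ is not invariant under $\partial$, since otherwise it would contain the curve. So the maximal ideal $\mathfrak m$ of the local ring at $V$ contains an element $f$ with $\partial f\notin\mathfrak m$. Then $\partial^d(f^d)\notin\mathfrak m$, whereas $\partial^dJ_{id}\subset J_{(i+1)d}\subset\mathfrak m$. Thus $f^d\notin J_{id}$, and $J_{id}$ has colength at least $d+1$ at $V$.

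Now apply the refined Bézout theorem [Fu98, Sections 12.2 and 12.3] to $\operatorname{codim}V$ general sections of $J_{id}\otimes\mathcal N$. It bounds this colength by $d$, a contradiction. ∎

### 3.2. The choice of torsion points

Let $v$ be an infinite place, $w\in W_v$ a unit vector and $x\in A_v(\mathbb C)$. The pullback of $L$ under $z\mapsto x+\exp(zw)$ has a holomorphic frame of norm $e^{-\pi N|z|^2/2}$, unique up to a constant of modulus one. In this frame a section $s$ becomes an entire function $f_{s,x}$.

For an orthonormal basis $s_1,\dots,s_n$ of $H^0(A_v,L)$, we define the continuous positive function
$$\Phi_v(x)=\sum_{i=1}^n\sum_{j=0}^{k_0}R^{-2j}\bigl|f^{(j)}_{s_i,x}(0)\bigr|^2 .$$
By the Cauchy–Schwarz inequality,
$$\bigl|f_{s,x}^{(j)}(0)\bigr|\le R^j\,\Phi_v(x)^{1/2}\,\|s\|_{L^2}\qquad(0\le j\le k_0).\tag{3.1}$$

**Lemma 3.4.** *The torsion points $x\in A(\overline{\mathbb Q})$ with $\sum_{v\mid\infty}n_v\log\Phi_v(x)\le\log3n$ are Zariski dense.*

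*Proof.* For $j\geq1$, apply Cauchy's formula on the circle $|z|^2=j/(\pi N)$ and integrate over $x$. The Haar measure is translation invariant, so
$$\int_{A_v}\bigl|f^{(j)}_{s_i,x}(0)\bigr|^2\,dx\ \le\ j!^2\Bigl(\frac{e\pi N}j\Bigr)^j\le(e\pi Nj)^j\le2^{-j}R^{2j}.$$
Hence $\int\Phi_v\le2n$.

The sets $A_v[r]$ equidistribute as $r\to\infty$. Therefore a proportion at least $\frac13-o(1)$ of the points of $A[r]$ satisfies $\sum n_v\Phi_v(x)\le3n$. A proper subvariety contains only a proportion $o(1)$. The claim follows from the concavity of the logarithm. ∎

### 3.3. The evaluation map

Choose points $x=x_1,\dots,x_n$ as in Lemma 3.4 such that no non-zero section of $L$ vanishes at all of them, and choose a model as in Theorem 2.1. Let $\mathcal V_0\subset\mathcal V$ consist of the sections vanishing on $x+B$. Put $\mathcal Q=\mathcal V/\mathcal V_0$ and $q=\operatorname{rk}\mathcal Q$. Since $L$ is ample and globally generated, $q\ge2$.

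Apply (2.1) to $\mathcal V_0$ and the successive evaluations at the $x_i$. By (3.1) this gives $\widehat{\deg}\,\mathcal V_0\le\frac{n-q}2\log3n$, and so
$$\widehat{\deg}\,\mathcal Q\ \ge\ -\frac n2h-\frac{n-q}2\log3n .\tag{3.2}$$

We consider the orthogonal sum
$$\mathcal E=\bigoplus_{m=0}^{M-1}(W^\vee)^{\otimes m}\otimes\mathcal Q,$$
with the norms of the $m$-th summand multiplied by $R^{-m}$. With the abbreviations $\mu=\widehat{\deg}\,W-\log R$ and $T=qM(M-1)/2$, its degree is $M\,\widehat{\deg}\,\mathcal Q-\mu T$.

For a linear form $z$ on $W$, we send $z^{\otimes m}\otimes s$ to the section $\frac{z^m}{m!}\,s$ on $W\times(x+B)$. The graph of $\exp$ is Zariski dense in $W\times B$, because $\mathbb G_a$ and $B$ have no common non-trivial quotient. Hence restriction to the translated graph is injective on $\mathcal E$.

We filter $\mathcal E$ by the order of vanishing along this curve. Let
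$$\varphi_k\colon\mathcal E_k\to(W^\vee)^{\otimes k}\otimes x^*\mathcal L$$
be the $k$-th derivative, not divided by $k!$. If $z$ is dual to $\partial\in W$, and $f_m$ represents $s_m$ in a local frame, then
$$\varphi_k\Bigl(\sum_mz^{\otimes m}\otimes s_m\Bigr)=\sum_m\binom km\,(\partial^{k-m}f_m)(x).\tag{3.3}$$
The set $J$ of those $k$ with $\varphi_k\ne0$ has $qM$ elements. By Lemma 3.3 they are all at most $k_0$.

Formula (3.3) shows that $\|\varphi_k\|_v\le1$ at the finite places. Together with (3.1), it shows that $\|\varphi_k\|_v\le(2R)^k\Phi_v(x)^{1/2}$ at the infinite places. Put
$$S=\sum_{k\in J}k\ \ge\ \frac{qM(qM-1)}2,\qquad \Gamma=-\sum_{k\in J}\sum_{v\nmid\infty}n_v\log\|\varphi_k\|_v\ \ge\ 0 .$$
Then (2.1) and (3.2) yield
$$\mu\,(S-T)+\Gamma\ \le\ S\log2+\frac{nM}2\,(h+\log3n).\tag{3.4}$$

### 3.4. Proofs of the upper bounds

*Proof of Proposition 3.1.* Take $N=2$ and $M=\lceil n(h+\log3n)/2\rceil$, so that $M\le2^g(g+2)(1+h)$. Since $q\ge2$, we have $S-T\ge S/2$ and $S-T\ge M^2$. Thus (3.4) gives $\mu\le2\log2+1$. It remains to insert
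$$R^2\le36\cdot8^g(g+1)(g+2)!\,(1+h)$$
and $36\cdot16e^2<4300$. ∎

*Proof of Proposition 3.2.* Take $M=1$ and $N=\lceil(P+1)^{1/g}\rceil$. Then $q=n$, $T=0$ and $S\ge nP/2$. Moreover $n=O_g(P)$ and $\log R=\frac{g+1}{2g}\log P+O_g(1)$.

Let $v\mid p$. By the definition of $\mathfrak a_v$, there is $a\in\mathcal O_v$ such that $\partial^p-a\partial$ maps integral functions near $x$ to functions divisible by $\mathfrak a_v$. Write $k=pj+r$ with $0\le r<p$. If the derivatives of $f$ of order less than $k$ vanish at $x$, then
$$(\partial^kf)(x)=\bigl((\partial^p-a\partial)^j\partial^rf\bigr)(x)\in\mathfrak a_v^{\,j}.$$
Hence $-\log\|\varphi_k\|_v\ge c_v(k/p-1)\log p$. Chebyshev's bound $\sum_{p\le P}\log p\le2P$ now gives $\Gamma\ge S\,\Sigma_P(W)-2nP$. Dividing (3.4) by $S$ proves the claim. ∎

*Proof of Theorem 1.1.* By Zarhin's trick [Za85], the variety $A'=(A\times A^\vee)^4$ has a principal polarization that pulls back to the product polarization under an isogeny $A^8\to A'$. We have $h(A')=8h(A)$ by [Ray85].

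The induced map $t_A\to t_{A'}$ from the first factor is integral, and it is isometric at the infinite places. So it does not decrease the degree of a line. Put $G=8g$. Proposition 3.1 for $A'$ and (2.2) give
$$\hat\mu_{\max}(t_A)\le\tfrac12\log(1+h(A))+\tfrac12\log\bigl(4300\,G(G+1)\cdot8^G\cdot(G+2)!\bigr).$$
For $G\ge8$, each of the three factors $4300\,G(G+1)$, $8^G$ and $(G+2)!$ is at most $G^G$. ∎

*Proof of Corollary 1.2.* A non-zero subspace $U\subset t_A^\vee$ has degree $\widehat{\deg}\,t_A^\vee+\widehat{\deg}\,U^\perp$, where $U^\perp\subset t_A$ has rank at most $g-1$. By (2.3) and Theorem 1.1, this degree is at most the stated bound. The bound is non-negative, so it also bounds the slope of $U$. ∎

## 4. Hilbert modular varieties

We now fix $F$ and $\sigma$, and we put $\delta=1-1/g$. From here on, implied constants depend only on $F$ and on the choices made in this section. We first prove Theorem 1.3 a) and then set up the geometry needed for b).

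### 4.1. Eigenlines

Let $K$ contain all conjugates of $F$, and let $d_F$ be the discriminant of $F$. For a place $v\mid p$ with $p\nmid d_F$, let $\tau=\tau_v$ be the embedding with $\tau(a)\equiv\sigma(a)^p$ modulo $v$ for all $a\in\mathcal O_F$.

The $p$-th power map commutes with $\mathcal O_F$, so it sends $W_\sigma$ to $W_\tau$ modulo $p$. In particular, $c_v=1$ for the line $W_\sigma$ if $\tau=\sigma$.

The places above $p$ with $\tau=\sigma$ have total weight $\sum n_v=r_p/g$, where $r_p$ is the number of primes of $F$ of norm $p$. By Mertens' theorem for $F$,
$$\sum_{p\le P}\ \sum_{v\mid p,\ \tau_v=\sigma}n_v\frac{\log p}p=\frac1g\log P+O(1).\tag{4.1}$$

*Proof of Theorem 1.3 a).* The smallest abelian subvariety $B$ tangent to $W_\sigma$ is stable under $\mathcal O_F$. Since $F$ is self-adjoint, the Riemann form vanishes on every $F$-line in $H_1(A,\mathbb Q)\cong F^2$. It is non-degenerate on $H_1(B,\mathbb Q)$, and so $B=A$.

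Proposition 3.2 and (4.1) now give $\widehat{\deg}\,W_\sigma\le\frac\delta2\log P+h(A)/P+O(1)$. We take $P=2+h(A)$. ∎

### 4.2. Compactification and heights

Let $X$ be a geometrically connected component of the moduli space with full level 3 structure. Let $\overline X$ be a smooth projective toroidal compactification, defined over $K$.

For a suitable multiple $N_0$ of $6d_Fd_K$, there is a smooth projective model of $\overline X$ over $\mathcal O_K[1/N_0]$ that carries a semi-abelian scheme. It contains a component $\mathcal X$ of the moduli scheme as an open subset ([Rap78], [Ch90]). The Hodge bundle splits into line bundles $\omega_\rho$, one for each embedding $\rho$ of $F$. We put $\lambda=\bigotimes_\rho\omega_\rho$.

On $\overline X$ the bundle $\lambda$ is big, and each $\omega_\rho$ is nef [Ka81]. The class $\omega_\sigma^2$ is numerically trivial. Indeed, the Chern form of $\omega_\sigma$ has square zero, and the Hodge metric is good in the sense of Mumford [Mu77].

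Fix an ample line bundle $\mathcal M$ on $\overline X$ such that $T_{\overline X}\otimes\mathcal M$ is globally generated. We extend the above model to a normal projective model $\overline{\mathcal X}$ over $\mathcal O_K$ to which $\mathcal M$ and the $\omega_\rho$ extend as line bundles. We equip them with smooth metrics on $\overline X(\mathbb C)$. This defines heights $h_{\omega_\rho}$, $h_\lambda$ and $h_{\mathcal M}$.

**Lemma 4.1.** *For $y\in X(\overline{\mathbb Q})$, the abelian variety $A_y$ satisfies*
$$\widehat{\deg}\,W_\rho\ge-h_{\omega_\rho}(y)-O(1)\qquad\text{and}\qquad h(A_y)\le h_\lambda(y)+O(1).$$

*Proof.* We compare the two norms on $W_\rho^\vee=y^*\omega_\rho$. At the finite places prime to $N_0$ they agree.

By Gabber's lemma [De85, Théorème 1.6], the universal family extends to a semi-abelian scheme over a normal proper $\mathcal O_K$-scheme that maps onto $\overline{\mathcal X}$. On its generic fibre, the Hodge bundle is the pullback of the one on $\overline X$. Two models of a vector bundle on a proper variety define comparable norms. So the ratio of our two norms is bounded at the places dividing $N_0$.

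At an infinite place, use the coordinates $z\in\mathbb H^g$ adapted to a cusp. Near a boundary point, $\omega_\rho$ has a frame whose squared Hodge norm is a constant times $\operatorname{Im}z_\rho$. This is bounded from below, so the Hodge norm is at least a constant times the smooth norm. The first inequality follows.

The second follows from (2.3), since $\widehat{\deg}\,t_A\ge\sum_\rho\widehat{\deg}\,W_\rho$. ∎

### 4.3. The diagonal curve

Over $z\in\mathbb H^g$ lies the torus $\mathbb C^g/(\mathcal O_Fz+\mathcal O_F^\vee)$, where $\mathcal O_F^\vee$ is the inverse different. The diagonal of $\mathbb H^g$ therefore defines a morphism $\iota\colon\overline Y\to\overline X$ from the compactified modular curve of full level $3d_F$. We may assume that it is defined over $K$. We call its image $C$.

If a point $u$ of the open modular curve corresponds to the elliptic curve $E$, then $A_{\iota(u)}$ is a quotient of $E\otimes\mathcal O_F$ by a subgroup of order $d_F$. Hence every $\iota^*\omega_\rho$ is the Hodge bundle of $\overline Y$. Write $\operatorname{ht}(j)$ for the Weil height of $j=j(E)$. For $y=\iota(u)$ we obtain
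$$h_{\omega_\rho}(y)=\tfrac1{12}\operatorname{ht}(j)+O(1),\qquad h_{\mathcal M}(y)=O\bigl(1+\operatorname{ht}(j)\bigr).\tag{4.2}$$

**Lemma 4.2.** *There is a constant $c_1$ such that, for all $k,l\ge0$, every non-zero section $s$ of $\omega_\sigma^k\otimes\lambda^l$ on $\overline X$ has multiplicity at most $c_1l$ at all but finitely many points of $C$.*

*Proof.* Let $m$ be the multiplicity of $s$ along $C$. Fix an ample bundle $\mathcal M'$ such that $I_C\otimes\mathcal M'$ is globally generated. Cut $\operatorname{div}s$ with $g-2$ general sections of this sheaf. The intersection is proper, and it is an effective $1$-cycle containing $C$ with multiplicity at least $m$.

Since $\omega_\sigma$ is nef and $\omega_\sigma^2\equiv0$, it follows that
$$m\,(\omega_\sigma\cdot C)\le l\,(\omega_\sigma\cdot\lambda\cdot\mathcal M'^{\,g-2}).$$
Finally, $\omega_\sigma\cdot C>0$. ∎

## 5. Vanishing along Goren–Oort divisors

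In this section we fix a place $v\mid p$ of $K$ with $p\nmid N_0$ and $\tau=\tau_v\ne\sigma$. In characteristic $p$, the Verschiebung induces the partial Hasse invariant $\omega_\tau\to\omega_\sigma^{p}$. It is dual to the $p$-th power map from $W_\sigma$ to $W_\tau$.

The zero scheme $Z$ of this invariant is a smooth divisor in the special fibre of $\mathcal X$ [GO00]. We let $I$ be the ideal sheaf of $Z$ in $\mathcal X_{\mathcal O_v}$, so that $Z$ has codimension two there.

**Proposition 5.1.** *Let $k,l\ge0$. Every section of $\omega_\sigma^k\otimes\lambda^l$ on $\mathcal X_{\mathcal O_v}$ is a section of $I^i\cdot(\omega_\sigma^k\otimes\lambda^l)$ for some integer $i\ge\max(0,\,k/p-l)$.*

We may pass to the Witt vectors of $\overline{\mathbb F}_p$. Let $H=\bigoplus H_\rho$ be the first de Rham cohomology of the universal family, so that $H_\rho$ has rank two and contains $\omega_\rho$. We write $\mathrm{Fr}$ for the absolute Frobenius of the special fibre.

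The next lemma is the reason for the exponent $k/p$. The special fibre alone would give only about $k/(2p)$.

**Lemma 5.2.** *On $Z$ there is an isomorphism $I/I^2\cong\omega_\tau\otimes\mathrm{Fr}^*H_\sigma^\vee$.*

*Proof.* Evaluate the Dieudonné crystal [BBM82] of the Frobenius twist of the universal family on $\mathcal X\otimes\mathbb Z/p^2$. Its $\tau$-component is a rank two bundle $\widetilde H$ lifting $\mathrm{Fr}^*H_\sigma$. It comes with maps $\mathsf F\colon\widetilde H\to H_\tau$ and $\mathsf V\colon H_\tau\to\widetilde H$ satisfying $\mathsf{VF}=p$. Modulo $p$ both maps have rank one, and the image of each is the kernel of the other.

Near a point of $Z$, choose sections $e'$ of $\widetilde H$ and $f$ of $H_\tau$ such that $e=\mathsf Fe'$ and $f'=\mathsf Vf$ do not vanish. Then $(e,f)$ and $(e',f')$ are bases. On $Z$ we have $\omega_\tau=\ker\mathsf V$, so $\omega_\tau$ has a generator $e+tf$, and
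$$\mathsf V(e+tf)=p\,e'+t\,f'.$$
Thus $t$ is a local equation of the partial Hasse invariant, and the zero ideal of $\mathsf V|_{\omega_\tau}$ is $(p,t)=I$.

We obtain a surjection $\omega_\tau\otimes\widetilde H^\vee|_Z\to I/I^2$. Both sides are locally free of rank two, so it is an isomorphism. ∎

The following curves are the pencils of [MB81]; see also [TX16] and [DK17].

**Lemma 5.3.** *Every closed point of $Z$ lies in the image of a morphism $\mathbb P^1\to Z$ along which $H_\sigma$ is trivial and*
$$\deg\omega_\sigma=-1,\qquad\deg\omega_\tau=p,\qquad\deg\omega_\rho=0\quad(\rho\ne\sigma,\tau).$$

*Proof.* Let $D=\bigoplus D_\rho$ be the contravariant Dieudonné module of the abelian variety $A$ at the given point. Write $\rho^+$ for the Frobenius translate of $\rho$, so that $\sigma^+=\tau$. Then $\omega_\rho=\mathsf VD_{\rho^+}/pD_\rho$, and the condition defining $Z$ is
$$\mathsf VD_{\tau^+}=\mathsf FD_\sigma.\tag{5.1}$$

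Replace $D_\tau$ by $D'_\tau=p^{-1}\mathsf FD_\sigma$. By (5.1) the result is again a Dieudonné module. It defines an $\mathcal O_F$-linear isogeny $A'\to A$ with kernel $\alpha_p$. The $\sigma$-component of $\operatorname{Lie}A'$ has dimension two, and the $\tau$-component is zero. So the $p$-th power map kills the $\sigma$-component, which is therefore the Lie algebra of a subgroup $\alpha_p^2\subset A'$.

Divide $A'\times\mathbb P^1$ by the subgroup scheme of $\alpha_p^2\times\mathbb P^1$ with Lie algebra $\mathcal O(-1)$. The Dieudonné module of a fibre arises from $D$ by replacing $D_\tau$ with a lattice strictly between $pD_\tau'$ and $D'_\tau$. Such a lattice has the same volume as $D_\tau$, so it is self-dual for the alternating form. Hence the family inherits the principal polarization, as well as the action of $\mathcal O_F$ and the level structure. It contains $A$, and it lies in $Z$ because (5.1) does not involve $D_\tau$.

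The bundles $H_\rho$ for $\rho\ne\tau$ are constant, and so are the $\omega_\rho$ for $\rho\ne\sigma,\tau$. The $\sigma$-component of the Lie algebra is $\mathcal O^2/\mathcal O(-1)$, so $\omega_\sigma=\mathcal O(-1)$. On $Z$, the map $\mathsf F$ identifies $(H_\sigma/\omega_\sigma)^{\otimes p}$ with $\omega_\tau$, so $\omega_\tau=\mathcal O(p)$. ∎

*Proof of Proposition 5.1.* Suppose that the section lies in $I^i$. It defines a section of $\omega_\sigma^k\otimes\lambda^l\otimes\operatorname{Sym}^i(I/I^2)$ on $Z$. By the two lemmas, this bundle restricts on each pencil to a direct sum of line bundles of degree
$$-k+(p-1)l+pi .$$
If $i<k/p-l$, this degree is negative. The pencils cover the reduced scheme $Z$, so the section on $Z$ is zero and the original section lies in $I^{i+1}$. ∎

## 6. Eigenlines of large degree

We deduce Theorem 1.3 b) from the following statement. Recall that the *essential minimum* $\operatorname{ess}$ of a height is the infimum of the numbers $t$ for which the points of height at most $t$ are Zariski dense.

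**Theorem 6.1.** *For integers $P\ge2$ we have, on $\overline X$,*
$$\operatorname{ess}\bigl(h_{\omega_\sigma}+\tfrac1Ph_\lambda\bigr)\ \le\ -\frac\delta2\log P+O(1).$$

In particular, the height of the nef line bundle $\omega_\sigma$ is unbounded from below on every non-empty open subset of $X$.

Let $\mathcal S_P$ be the set of places $v\mid p$ of $K$ with $p\le P$, $p\nmid N_0$ and $\tau_v\ne\sigma$. We use the same symbol for the places above these in finite extensions of $K$. By (4.1),
$$\sum_{v\in\mathcal S_P}n_v\frac{\log p}p=\delta\log P+O(1).\tag{6.1}$$

### 6.1. Test points on the diagonal

Let $E$ be a semistable elliptic curve and $v\in\mathcal S_P$. If $E$ has good reduction at $v$, we define $a_v(E)\in[0,1]$ by
$$p^{-a_v(E)}=\max\bigl(|p|_v,\,|\mathrm{Ha}(E)|_v\bigr),$$
where $\mathrm{Ha}$ is a lift of the Hasse invariant. Otherwise we put $a_v(E)=0$.

Let $y=\iota(u)$ be a point attached to $E$, and suppose that the reduction is good. The isogeny $E\otimes\mathcal O_F\to A_y$ has degree prime to $p$. So the $p$-th power map from $W_\sigma$ to $W_\tau$ is given by $\mathrm{Ha}(E)$. It follows that
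$$c_v=a_v(E)\qquad\text{and}\qquad|y^*I|_v=p^{-a_v(E)}.\tag{6.2}$$

We define a modified height of $j=j(E)$ by
$$\eta_P(j)=\frac1{12}\operatorname{ht}(j)-\sum_{v\in\mathcal S_P}n_v\,a_v(E)\frac{\log p}p .$$

**Proposition 6.2.** *For every $P\geq 2$ there are infinitely many $j\in\overline{\mathbb Q}$ with*
$$\eta_P(j)\le-\frac\delta2\log P+O(1)\qquad\text{and}\qquad\operatorname{ht}(j)=O(\log P).$$

*Proof.* We first bound $\eta_P$ from below. Apply Proposition 3.2 to the eigenline $W_\sigma$ of $A_y$, and use (4.1), (6.2), Lemma 4.1 and (4.2). This gives
$$-\eta_P(j)\le\frac\delta2\log P+\frac{g\operatorname{ht}(j)}{12P}+O(1).$$
If $\eta_P(j)\le0$, then $\operatorname{ht}(j)=O(\log P)$ by (6.1). Hence, for all $j$,
$$\eta_P(j)\ge-\frac\delta2\log P-O(1).\tag{6.3}$$

Next we realize $12\eta_P$ as the height of a semipositive adelic metric on $\mathcal O_{\mathbb P^1}(1)$. For $p\ge5$, the Eisenstein series $E_{p-1}$ lifts the Hasse invariant, and $\Pi_p=E_{p-1}^{12}/\Delta^{p-1}$ is a monic polynomial of degree $p-1$ in $\mathbb Z_{(p)}[j]$. At $v\in\mathcal S_P$ we use the Green function
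$$g_v(j)=\frac1p\log\max\bigl(|\Pi_p(j)|_v,\,|p|_v^{12}\bigr)+\frac1p\log^+|j|_v .$$
At all other places we use $\log^+|j|_v$. These metrics are semipositive. For $v\in\mathcal S_P$ we have
$$g_v-\log^+|j|_v=-12\,a_v(E)\frac{\log p}{p},$$
so the resulting height is $12\eta_P$. Its value at $j=\infty$ is zero.

The difference $g_v-\log^+|j|_v$ vanishes at the Gauss point. The curvature measure of $g_v$ has mass $1/p$ at that point. Its remaining mass $(p-1)/p$ is supported where $|\Pi_p|_v=|p|_v^{12}$, and there the difference equals $-12\log p/p$. The standard metric has self-intersection zero. So by (6.1) the new metric has self-intersection
$$-12\sum_{v\in\mathcal S_P}n_v\frac{(p-1)\log p}{p^2}=-12\,\delta\log P+O(1).$$

By Zhang's inequality [Zh95b, Theorem 1.10], the self-intersection is at least the sum of the essential minimum and the infimum of the height. Together with (6.3), this gives $\operatorname{ess}(\eta_P)\le-\frac\delta2\log P+O(1)$. The bound for $\operatorname{ht}(j)$ follows again from (6.1). ∎

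### 6.2. Evaluating a small section

**Lemma 6.3.** *There is a constant $c_2$ with the following property. Let $s\ne0$ be a section of $\omega_\sigma^k\otimes\lambda^l$ on $\overline{\mathcal X}$, with $k,l\ge0$, whose sup norm is at most $e^{-r}$ at every infinite place. Let $y=\iota(u)$ be attached to $E$, and let $m$ be the multiplicity of $s$ at $y$. Then for every $P$*
$$k\,h_{\omega_\sigma}(y)+l\,h_\lambda(y)+m\,h_{\mathcal M}(y)\ \ge\ r-c_2(k+l+m)+\sum_{v\in\mathcal S_P}n_v\Bigl(\frac kp-l-m\Bigr)a_v(E)\log p .$$

*Proof.* Fix finitely many sections $\xi_\nu$ generating $T_{\overline X}\otimes\mathcal M$. After multiplying them by an integer, we may assume that they extend to $\mathcal M$-valued derivations on $\overline{\mathcal X}$.

The leading term of $s$ at $y$ is a non-zero form of degree $m$ on the tangent space. Evaluate it at $\sum_\nu t_\nu\xi_\nu(y)$, and let $b$ be a non-zero coefficient of the resulting polynomial, say that of $t^\alpha$. Then $b$ lies in the fibre of $\omega_\sigma^k\otimes\lambda^l\otimes\mathcal M^m$ at $y$. So the left-hand side of the claim equals $-\sum_vn_v\log\|b\|_v$. We estimate the terms of this sum.

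At an infinite place, Cauchy's inequalities on a fixed finite cover by polydiscs give $\log\|b\|_v\le-r+O(k+l+m)$.

At a place $v\mid N_0$, the element $\alpha!\,b=(\xi^\alpha s)(y)$ is integral. Hence $\log\|b\|_v\le m\log p$.

At the other finite places the model is smooth. In formal coordinates centred at the section $y$, the section $s$ is a power series with integral coefficients. The element $b$ is an integral combination of its coefficients of degree $m$, so $\|b\|_v\le1$.

Suppose finally that $v\in\mathcal S_P$ and $a_v(E)>0$. Then $y$ specializes into $Z$. By Proposition 5.1, the power series lies in $(p,t)^i$ with $i\ge k/p-l$, where $t$ lifts the partial Hasse invariant. If $i\geq m$, its coefficients of degree $m$ lie in $(p,t(y))^{i-m}$. By (6.2) we get
$$\log\|b\|_v\le-\Bigl(\frac kp-l-m\Bigr)a_v(E)\log p.$$
If $i<m$, this inequality holds trivially. Summing over all places proves the lemma. ∎

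### 6.3. Proof of the lower bound

We use the following theorem. For semipositive metrics it is due to Ballaÿ [Ba21], but our metrics are not semipositive, by Lemma 5.3.

**Theorem 6.4** (Qu–Yin [QY24, Corollary 5.4]). *An adelic line bundle with non-negative essential minimum on an integral projective variety over $\mathbb Q$ is pseudo-effective. That is, its sum with any positive rational multiple of a big adelic line bundle is big.*

*Proof of Theorem 6.1.* The bundle $\mathcal L=\omega_\sigma^P\otimes\lambda$ is big on $\overline X$. Write $\mathcal L(c)$ for $\mathcal L$ with its archimedean metrics multiplied by $e^{-c}$. By Kodaira's lemma, $\mathcal L(c)$ is arithmetically big for large $c$.

Let $t$ be a real number smaller than the essential minimum in the theorem. By Theorem 6.4, the bundle $\mathcal L(-Pt')$ is pseudo-effective for some $t'>t$. Adding a small multiple of $\mathcal L(c)$ shows that $\mathcal L(-Pt)$ is big. Hence for some $l\ge1$ and $k=Pl$ there is a non-zero section $s$ of $\omega_\sigma^k\otimes\lambda^l$ on $\overline{\mathcal X}$ with sup norms at most $e^{-kt}$.

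Proposition 6.2 provides infinitely many points $y\in C$. By Lemma 4.2 we can choose one at which $s$ has multiplicity $m\le c_1l$. By (4.2), both $h_\lambda(y)$ and $h_{\mathcal M}(y)$ are $O(\log P)$.

Apply Lemma 6.3 with $r=kt$ and divide by $k$. Using (4.2) and $\sum_{p\le P}\log p\le2P$, we obtain
$$t\ \le\ \eta_P(j)+O\Bigl(\frac{\log P}P\Bigr)+O(1)\ \le\ -\frac\delta2\log P+O(1).$$
The implied constant does not depend on $t$ or $P$, which proves the theorem. ∎

*Proof of Theorem 1.3 b).* By Theorem 6.1 and Lemma 4.1, for every integer $P\ge2$ the points $y\in X(\overline{\mathbb Q})$ with
$$\widehat{\deg}\,W_\sigma\ \ge\ \frac\delta2\log P+\frac{h(A_y)}P-O(1)$$
are Zariski dense. For $h\ge0$ we have
$$\frac\delta2\log(1+h)\le\frac\delta2\log P+\frac\delta2\log\Bigl(1+\frac hP\Bigr)\le\frac\delta2\log P+\frac hP .$$
So these points satisfy the inequality in b), with a constant independent of $P$.

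By part a) they also satisfy $\log(1+h(A_y))\ge\log P-O(1)$. Hence $h(A_y)\ge h_0$ once $P$ is large. ∎

## 7. Notations

For reference we list the symbols that occur in more than one section.

| Symbol | Meaning |
|---|---|
| $t_A$, $h(A)$ | hermitian tangent space and Faltings height (Section 2.2) |
| $n_v$ | weight of the place $v$ (Section 2.1) |
| $c_v$, $\Sigma_P(W)$ | valuation of the $p$-curvature of a line, and its weighted sum (Section 2.3) |
| $W_\sigma$, $\omega_\sigma$, $\lambda$ | eigenline, its dual bundle, and the determinant of the Hodge bundle |
| $\delta$, $\tau_v$ | the number $1-1/g$, and the Frobenius translate of $\sigma$ at $v$ |
| $X\subset\overline X$, $\mathcal X\subset\overline{\mathcal X}$ | Hilbert modular variety, its compactification, and their models |
| $C=\iota(\overline Y)$ | diagonal modular curve (Section 4.3) |
| $Z$, $I$ | Goren–Oort divisor and its ideal in the integral model (Section 5) |
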